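\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm,algpseudocode}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\obj}{\mathrm{obj}}
\newcommand{\cov}{\mathrm{cov}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}

\begin{document}
\title{Nearly Optimal Rounding of the Cluster LP for Correlation Clustering}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In Correlation Clustering, every pair of vertices is labeled $+$ or $-$, and one seeks a partition that disagrees with as few labels as possible. The best algorithms round the cluster LP of Cao, Cohen-Addad, Lee, Li, Newman and Vogl, who placed its integrality gap between $4/3$ and $1.485$. Garc\'ia-Soriano and Schohn lowered the upper bound to $1.3865$. Both upper bounds are computer-assisted.

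We round the cluster LP within a factor $1.35$, which gives a $(1.35+\eps)$-approximation. Earlier algorithms take the better of a cluster-based and a pivot-based rounding. Ours runs the first for a fixed time and lets the second finish. The proof can be checked by hand.

We also prove that a gap of $4/3-\eps$ survives $n^{\Omega_\eps(1)}$ rounds of Sherali--Adams on top of the cluster LP, confirming a prediction of Cao et al. Thus the gap of the cluster LP, and of every constant level of this hierarchy, is determined to within $1.25\%$. Whether it is exactly $4/3$ remains open.
\end{abstract}

\section{Introduction}

Correlation Clustering, due to Bansal, Blum and Chawla~\cite{BBC}, asks for the partition that best explains a collection of pairwise similarity judgments. An instance is a complete graph $(V,E^+\uplus E^-)$. A clustering pays one for each $+$edge that it cuts and one for each $-$edge that it does not cut.

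The standard LP has gap at least $2$~\cite{CGW}, and pivot-based roundings of it achieve $2.5$~\cite{ACN} and $2.06$~\cite{CMSY}. Stronger relaxations led to $1.994+\eps$~\cite{CLN} and $1.73+\eps$~\cite{CLLN}. Cao et al.~\cite{Cao} then introduced the cluster LP, showed how to solve it approximately, rounded it within $1.485$, and constructed instances with gap approaching $4/3$. The best ratio in the literature is $1.3865+\eps$, by Garc\'ia-Soriano and Schohn~\cite{GS}.

This leaves two questions. How well can the cluster LP be rounded? Would further lifting do much better? We answer both up to a factor of $81/80$.

\subsection{Our Results}

The cluster LP has a variable $z_S\ge0$ for every nonempty $S\subseteq V$:
\[
\min\ \obj(x)=\sum_{uv\in E^+}x_{uv}+\sum_{uv\in E^-}(1-x_{uv})
\quad\text{s.t.}\quad \sum_{S\ni u}z_S=1\ \ \forall u,\qquad
\sum_{S\supseteq\{u,v\}}z_S=1-x_{uv}\ \ \forall uv .
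\]

\begin{theorem}\label{thm:round}
There is a randomized polynomial-time algorithm that, given the nonzero coordinates of a feasible solution $(z,x)$, outputs a clustering of expected cost at most $1.35\cdot\obj(x)$. In particular, the integrality gap of the cluster LP is at most $1.35$.
\end{theorem}

A feasible solution with polynomial support and value at most $1+\eps$ times the optimum can be found in time $n^{\mathrm{poly}(1/\eps)}$~\cite{Cao}, and even in time $2^{\mathrm{poly}(1/\eps)}n^{O(1)}$~\cite{GS}.

\begin{coro}
For every $\eps>0$, Correlation Clustering has a randomized $(1.35+\eps)$-approximation that runs in time $2^{\mathrm{poly}(1/\eps)}n^{O(1)}$.
\end{coro}

Cao et al.\ expected their gap to persist under Sherali--Adams lifting, but left this unproved. We show that it does.

\begin{theorem}\label{thm:gap}
For every $\eps>0$ there is $\gamma>0$ such that, for infinitely many $n$, some $n$-vertex instance has integrality gap at least $4/3-\eps$ after $n^\gamma$ rounds of Sherali--Adams applied to the cluster LP.
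\end{theorem}

We do not close the remaining interval $[4/3,\,1.35]$. We conjecture that $4/3$ is the true value.

\subsection{Further Related Work}

Approximation within a factor below $24/23$ is NP-hard under randomized reductions~\cite{Cao}. The cluster LP can be solved approximately in sublinear time~\cite{Cao25}, and local search gives a $1.847$-approximation without an LP~\cite{Comb}.

Our algorithm and its analysis borrow several ideas. The cluster-based rounding of~\cite{CLLN,Cao} is a form of Kleinberg--Tardos rounding~\cite{KT}. The triangle analysis comes from~\cite{ACN,CMSY}, and correlated sampling around the pivot from~\cite{CLN}. Covariance constraints on triangles were introduced in~\cite{Cao}. From~\cite{GS} we take the use of one explicit variance inequality, and of a rule that moves continuously between following and ignoring the sampled cluster. A random threshold common to all vertices is familiar from~\cite{CKR}. The proof of Theorem~\ref{thm:gap} follows the route suggested in~\cite{Cao}, applying their line-graph construction to the Max-Cut instances of~\cite{CMM}.

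\section{Overview and Algorithm}

Write $y_{uv}=1-x_{uv}$ and $y_{uvw}=\sum_{S\supseteq\{u,v,w\}}z_S$. Throughout, $x$ and $y$ with the same subscript, or with none, sum to $1$.

\subsection{Rounding the Cluster LP}

\paragraph{Stopping early.}
The cluster-based rounding is good on $-$edges, but loses a factor close to $2$ on $+$edges with $y$ near $1$. A pivot can keep such $+$edges together, at the price of more errors around $-$edges with small $y$. Previous analyses average the two algorithms, so the pivot has the same weight on every pair.

We instead stop the cluster-based rounding at time $\ln2$. Both endpoints of a pair are still unclustered with probability $2^{-(2-y)}$. Hence the pivot has weight about $1/2$ on pairs with $y$ near $1$, where it is needed, and only about $1/4$ on pairs with $y$ near $0$. We can therefore give it much larger budgets on $-$edges.

\paragraph{The pivot rule.}
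Let $\bar y=\min\{y,5/7\}$ and define
\[
\rho(y)=\max\Big\{0,\ 2-\frac1{2\min\{x,y\}}\Big\},\qquad
\lambda(y)=1.9\,\bar y-0.7\,\bar y^2,
\]
with $\rho(0)=\rho(1)=0$. The function $\rho$ vanishes outside $(1/4,3/4)$, increases up to $\rho(1/2)=1$, and then decreases. Also $\lambda(5/7)=1$. A $+$neighbor of the pivot follows a sampled LP cluster with probability $\rho(y)$, and otherwise rounds $y$ to the nearest integer. One threshold $\theta$ makes this choice for all $+$neighbors.

\begin{algorithm}[h]
\caption{Two-Phase Rounding}\label{alg}
\begin{algorithmic}[1]
\State $V'\gets V$; give each $S$ with $z_S>0$ an independent exponential clock of rate $z_S$
\For{each $S$ whose clock is at most $\ln 2$, in increasing order of clocks} \Comment{Phase 1}
  \State output $S\cap V'$ if it is nonempty; \ $V'\gets V'\setminus S$
\EndFor
\While{$V'\ne\emptyset$} \Comment{Phase 2}
  \State pick $u\in V'$ uniformly, $S\ni u$ with probability $z_S$, and $\theta\in[0,1)$ uniformly; \ $C\gets\{u\}$
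  \For{each $v\in V'$ with $uv\in E^+$}
     \State if $\theta<\rho(y_{uv})$, add $v$ to $C$ iff $v\in S$; otherwise add $v$ to $C$ iff $y_{uv}>1/2$
  \EndFor
  \State add each $v\in V'$ with $uv\in E^-$ to $C$ independently with probability $\lambda(y_{uv})$
  \State output $C$; \ $V'\gets V'\setminus C$
\EndWhile
\end{algorithmic}
\end{algorithm}

A $+$neighbor with value $y$ joins the pivot with probability
\[
p(y)=\min\{1,\max\{0,\,2y-\tfrac12\}\}.
\]

\paragraph{Budgets.}
Each edge $e$ receives a budget $F_e=F^+(y_e)$ or $F_e=F^-(y_e)$, according to its sign. Budgets are measured in thirds of a disagreement:
\[
F^+(y)=\begin{cases}4-\frac92p(y)+\frac54p(y)^2& y\le 3/4,\\[2pt] 2x+4x^2& y\ge3/4,\end{cases}
\qquad\qquad F^-(y)=(6-2\bar y)\,\lambda(y).
\]
For $1/4\le y\le3/4$, the first expression equals $2x+4x^2+(x-\frac14)^2$.

\begin{lemma}\label{lem:pivot}
Started from any $V'\subseteq V$, Phase 2 has expected cost at most $\frac13\sum_{e\in\binom{V'}2}F_e$ on the pairs inside $V'$.
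\end{lemma}

\begin{lemma}\label{lem:budget}
Let $(\ell,\kappa,F)$ be $\big(x,\frac{2x}{1+x},F^+(y)\big)$ or $\big(y,\frac{y}{2-y},F^-(y)\big)$. Then for all $y\in[0,1]$,
\[
\big(1-2^{y-2}\big)\,\kappa+2^{y-2}\,F/3\ \le\ 1.35\,\ell .
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Fix a pair $uv$ with value $y$. The sets meeting $\{u,v\}$ have total rate $2-y$, and those containing both vertices have total rate $y$. So both vertices survive Phase 1 with probability $2^{y-2}$. Otherwise the first set meeting $\{u,v\}$ decides the pair. The identity of this set is independent of its clock, so the pair is then violated with probability $\kappa$. By Lemma~\ref{lem:pivot}, the expected cost is at most the sum over all pairs of the left side in Lemma~\ref{lem:budget}. This is at most $1.35\cdot\obj(x)$.
\end{proof}

\subsection{The Gap}

In the line graph of a regular graph $H$, the stars of $H$ are cliques. If $H$ is bipartite, the stars on one side keep half of the $+$edges. If no cut of $H$ has much more than half of its edges, every clustering pays about two thirds of the number of $+$edges, or more. Sherali--Adams cannot tell these two situations apart. Since a variable $z_S$ describes a whole cluster, we first make the degree of $H$ constant, so that each cluster depends on few cut variables.

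\paragraph{Organization.}
Section~\ref{sec:tri} proves Lemma~\ref{lem:pivot}, and Section~\ref{sec:gap} proves Theorem~\ref{thm:gap}. Lemma~\ref{lem:budget} is a one-variable calculation, given in Appendix~\ref{app}.

\section{Triangle Analysis for the 1.35-Approximation}\label{sec:tri}

\paragraph{Notation and Useful Observations.}
Fix an iteration of Phase 2 and a pivot. The \emph{surplus} of a pair $e\subseteq V'$ is
\[
F_e\Pr[e\cap C\neq\emptyset]-3\Pr[e\text{ is violated in this iteration}].
\]
For a $+$edge with budget $F$ and joining probability $p$, put
\[
K=3-F/2,\qquad B=3-F=2K-3,\qquad g=Kp-B .
\]
If its endpoints join $C$ with probabilities $\pi$ and $\pi'$, and both join with probability $q$, then its surplus is $2Kq-B(\pi+\pi')$. Note that $K\in[1,3]$ is nondecreasing in $y$.

For $y\ge3/4$ we have $K=3-x-2x^2$ and $g=x+2x^2$. For $y\le3/4$, the quantities $K,B,g$ are the following polynomials in $p$:
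\[
k(p)=1+\tfrac94p-\tfrac58p^2,\qquad b(p)=2k(p)-3,\qquad g(p)=1-\tfrac72p+\tfrac72p^2-\tfrac58p^3 .
\]
Around $p=1/2$ they read
\begin{equation}\label{eq:center}
k(\tfrac12+\mu)=\tfrac{63}{32}+\tfrac{13}8\mu-\tfrac58\mu^2,\qquad
g(\tfrac12+\mu)=\tfrac3{64}-\tfrac{15}{32}\mu+\tfrac{41}{16}\mu^2-\tfrac58\mu^3 .
\end{equation}
The latter is at least $\frac3{64}-\frac{15}{32}\mu+\frac94\mu^2>0$. So $g\ge0$ on every $+$edge.

Consider a triangle $uvw$ with $t=y_{uvw}$. Any two of its edges share a vertex, so their values $y,y'$ satisfy
\begin{equation}\label{eq:t}
\max\{0,\,y+y'-1\}\le t\le\min\{y,y'\}.
\end{equation}
In particular, the $x$-values obey the triangle inequality.

\begin{claim}\label{cl:joint}
Let $v,w$ be $+$neighbors of the pivot $u$ with $y_{uv}\le y_{uw}$. Then
\[
\Pr[v,w\in C]=p(y_{uv})-\min\{\rho(y_{uv}),\rho(y_{uw})\}\,(y_{uv}-y_{uvw}).
\]
\end{claim}
\begin{proof}
If $v$ is rounded up without consulting $S$, then so is $w$. If $w$ is rounded down without consulting $S$, then so is $v$. Hence $v\in C$ and $w\notin C$ exactly when both follow $S$, $v\in S$, and $w\notin S$.
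\end{proof}

\begin{claim}\label{cl:sqrt}
For $0\le p\le r\le1$, let $D=\big(\sqrt{k(r)}-\sqrt{k(p)}\big)^2$. Then
\[
D\le\frac{k(r)-k(p)}4\qquad\text{and}\qquad D\cdot\min\{pr,(1-p)(1-r)\}\le\frac{k(r)-k(p)}{40}.
\]
\end{claim}
\begin{proof}
Write $D=\vartheta\,(k(r)-k(p))$, where $\vartheta=\frac{\sqrt{k(r)}-\sqrt{k(p)}}{\sqrt{k(r)}+\sqrt{k(p)}}$. Since $1\le k\le\frac{21}8$, we have $\vartheta<\frac14$.

Let $p=m-\delta$, $r=m+\delta$ and $\nu=\min\{m,1-m\}$. The minimum in the claim is $\nu^2-\delta^2$. From $k(p)\ge1+\frac{13}8p$ we get $k(p)k(r)\ge1+\frac{13}4m$. Therefore
\[
\vartheta\,(\nu^2-\delta^2)\le\frac{k'(m)\,\delta(\nu^2-\delta^2)}{2\sqrt{1+13m/4}}\le\frac{k'(m)\,\nu^3}{3\sqrt3\,\sqrt{1+13m/4}} .
\]
The last expression increases on $[0,\frac12]$ and decreases on $[\frac12,1]$. At $m=\frac12$ it is below $0.0242$.
\end{proof}

Two events of probabilities $p$ and $r$ have covariance at least $-\min\{pr,(1-p)(1-r)\}$. This is how the second bound will be used.

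\paragraph{Reduction to triangles.}
For a triangle $T$, add up the surpluses of its three edges, each taken with the opposite vertex as pivot. Then, for each vertex $u$ of $T$ whose edges $uv,uw$ are both positive, subtract
\[
2\sqrt{K_{uv}K_{uw}}\ \mathrm{Cov}\big(1_{v\in C},1_{w\in C}\mid u\text{ is the pivot}\big).
\]
Call the result $\Theta(T)$.

\begin{lemma}\label{lem:tri}
Every triangle $T$ satisfies $\Theta(T)\ge0$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:pivot}]
A $-$edge incident to the pivot has surplus $F^--3\lambda\ge0$. A $+$edge incident to the pivot has surplus
\[
3p-B=Kp(1-p)+(1+p)g\ \ge\ Kp(1-p).
\]
Hence the total surplus, summed over all pivots and all pairs in $V'$, is at least
\[
\sum_{T\in\binom{V'}3}\Theta(T)+\sum_{u\in V'}\mathrm{Var}\Big(\sum_{v\in V':\,uv\in E^+}\sqrt{K_{uv}}\,1_{v\in C}\ \Big|\ u\text{ is the pivot}\Big)\ \ge\ 0 .
\]
So in each iteration, three times the expected cost is at most the expected budget of the pairs that leave $\binom{V'}2$. Every pair leaves exactly once.
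\end{proof}

The next four subsections prove Lemma~\ref{lem:tri}. Most cases end with a quadratic whose sign is read off from its discriminant.

\subsection{$+\!+\!+$ Triangles}

Number the edges so that $y_1\le y_2\le y_3$, and give $p,\rho,F,K,g$ the same subscripts. Let $\rho_{ij}=\min\{\rho_i,\rho_j\}$. As $\rho$ is unimodal, $\rho_{13}\le\min\{\rho_{12},\rho_{23}\}$. Put
\[
a=y_2-y_1,\qquad c=y_1-t,\qquad m=\tfrac12(p_1+p_2),\qquad d=\tfrac12(p_2-p_1).
\]
Then $0\le d\le a$. By~\eqref{eq:t}, $c\ge0$ and $a+c\le x_3$.

Let $q_i$ be the probability that both endpoints of edge $i$ join the opposite pivot. For $\{i,j,l\}=\{1,2,3\}$, let $\cov_i=q_i-p_jp_l$. By Claim~\ref{cl:joint},
\[
q_1=p_2-\rho_{23}(a+c),\qquad q_2=p_1-\rho_{13}c,\qquad q_3=p_1-\rho_{12}c .
\]
Thus $w:=q_1-q_2$ and $X:=q_1+q_2-2q_3$ satisfy
\begin{equation}\label{eq:wX}
w\le(2-\rho_{23})\,d,\qquad X+\rho_{13}c=2d+2\rho_{12}c-\rho_{23}(a+c)\le(2-\rho_{23})\,x_3 .
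\end{equation}
Let $\bar K=(K_1+K_2)/2$. Substituting $2\sqrt{K_jK_l}=K_j+K_l-(\sqrt{K_j}-\sqrt{K_l})^2$ into the definition of $\Theta$ gives
\begin{equation}\label{eq:main}
\Theta=\sum_i g_i(p_j+p_l)-X(K_3-\bar K)-\tfrac32w(K_2-K_1)+\sum_i\big(\sqrt{K_j}-\sqrt{K_l}\big)^2\cov_i .
\end{equation}

\paragraph{Case 1: $y_2\ge3/4$.}
Here $p_2=p_3=1$, all covariances vanish, and $\Theta=F_1+F_2+F_3-6(1-p_1)$. This is nonnegative if $x_1\le\frac14$. Otherwise $\frac14<x_1\le x_2+x_3\le\frac12$, and
\[
\Theta\ge(2x_1+4x_1^2)+(2x_1+2x_1^2)-6(2x_1-\tfrac12)=6x_1^2-8x_1+3>0 .
\]

\paragraph{Case 2: $y_2+y_3\le1$.}
If $y_2\le\frac14$, then all $q_i$ and $\cov_i$ vanish, and~\eqref{eq:main} is nonnegative. Otherwise $y_3\le\frac34$, $p_2\le\frac12$, $p_2+p_3\le1$, and $\rho_1\le\rho_2\le\rho_3$. So $q_2=q_3$ and $X=w$. With $s=\frac12-p_1\in[0,\frac12]$, we have
\[
w\le\frac{p_2-p_1}{1+2p_2}\le\frac s2,\qquad
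K_2+K_3-2K_1\le k'(p_1)(p_2+p_3-2p_1)\le2s\,k'(p_1)(p_2+p_3).
\]
The two middle terms of~\eqref{eq:main} add up to $-w(K_2+K_3-2K_1)$. By Claim~\ref{cl:sqrt}, the last sum is at least $-(K_3-K_1)/20\ge-(K_2+K_3-2K_1)/20$. Using~\eqref{eq:center},
\[
\frac{\Theta}{p_2+p_3}\ \ge\ g(p_1)-\big(s^2+\tfrac s{10}\big)k'(p_1)=\tfrac3{64}+\tfrac{49}{160}s+\tfrac{13}{16}s^2-\tfrac58s^3>0 .
\]

\paragraph{Preparation for the remaining cases.}
From now on, $y_2<\frac34$ and $y_2+y_3>1$. Write $x=x_3$ and $r=p_3$. Then $d\le x<\frac12$, $\rho_{23}=\rho_3$, and $(2-\rho_3)x=\min\{2x,\frac12\}$. Expanding around $m$ gives $\bar K=k(m)-\frac58d^2$, $K_2-K_1=2d\,k'(m)$, and
\begin{equation}\label{eq:gain}
g_1(p_2+r)+g_2(p_1+r)=2g(m)(m+r)+d^2\big[7(1-m)+r(7-\tfrac{15}4m)\big]+\tfrac54d^4 .
\end{equation}

\begin{claim}\label{cl:cov}
$\cov_2\ge-\rho_{13}c$ and $\cov_3\ge-\rho_{13}c$.
\end{claim}
\begin{proof}
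We have $\cov_2=p_1(1-p_3)-\rho_{13}c$ and $\cov_3=p_1(1-p_2)-\rho_{12}c$. Only the second bound needs proof, and only when $\rho_1>\rho_3$. In that case $y_1>\frac14$, so $a=d$. Since $\rho_{12}-\rho_3\le\rho_{12}(1-\rho_3)$ and $c\le x-d$, it suffices to prove
\[
4p_1(1-p_2)\ \ge\ \rho_{12}(1-d)(1-2d)\qquad\text{and}\qquad(1-d)(1-2d)\ \ge\ 4(1-\rho_3)(x-d).
\]
For the first inequality, note that $1-p_2\ge\rho_{12}x_2$ and $p_1\ge\rho_{12}y_1$. If $m\ge\frac12$, then $4p_1x_2=m(3-2m)-3d+2d^2\ge(1-d)(1-2d)$. If $m\le\frac12$, the same bound holds for $4y_1(1-p_2)$ by symmetry.

In the second inequality, the right side is at most $1-4d$ when $x\le\frac14$. Otherwise it equals $(2-4x)(1-d/x)$. This is at most $1-3d$ for $x\le\frac13$, and at most $(1-x)(1-2d)$ for $x\ge\frac13$. Each of these bounds is at most $(1-d)(1-2d)$.
\end{proof}

\paragraph{Case 3: $x\le1/4$.}
Here $r=1$ and $\rho_3=0$. So $\cov_1=0$, and by Claim~\ref{cl:cov} the last sum in~\eqref{eq:main} is nonnegative. Insert $X\le2x$, $w\le2d$ and~\eqref{eq:gain}. The coefficient of $d^2$ is $\frac12-\frac54x-\frac{13}4m\ge-\frac{13}4m$. As $d\le x$, we obtain
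\[
\Theta\ge2g(m)(1+m)-2x\big(2-\tfrac{13}4m+\tfrac58m^2\big)+x^2\big(2+\tfrac34m\big).
\]
This quadratic in $x$ is nonnegative, because
\begin{align*}
2g(m)(1+m)\big(2+\tfrac34m\big)-\big(2-\tfrac{13}4m+\tfrac58m^2\big)^2
&=m\big(\tfrac92-\tfrac{269}{16}m+\tfrac{249}{16}m^2+\tfrac{91}{64}m^3-\tfrac{15}{16}m^4\big)\\
&\ge m\,(4.5-16.94m+16.04m^2)\ \ge\ 0 .
\end{align*}
Here we used $\frac{91}{64}m^3-\frac{15}{16}m^4\ge0.48m^3\ge0.48(m^2-\frac m4)$.

\paragraph{Case 4: $1/4<x<1/2$.}
By Claims~\ref{cl:sqrt} and~\ref{cl:cov}, the last sum in~\eqref{eq:main} is at least
\[
-\tfrac14\rho_{13}c\,(K_2+K_3-2K_1)-\tfrac1{40}(K_3-K_2)\ \ge\ -\big(\rho_{13}c+\tfrac1{40}\big)(K_3-\bar K).
\]
By~\eqref{eq:wX}, $X+\rho_{13}c\le\frac12$ and $w\le d/(2x)$. Together with~\eqref{eq:gain}, this gives $\Theta\ge I+(d/x)^2N$, where
\begin{align*}
I&=2g(m)(m+r)+2m\,g(r)-\tfrac{21}{40}\big(k(r)-k(m)\big),\\
N&=x^2\big[7(1-m)+r(7-\tfrac{15}4m)-\tfrac{21}{64}\big]-\tfrac32x\,k'(m).
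\end{align*}
It remains to show $I\ge0$ and $I+N\ge0$. Put $m=\frac12+\mu$ and $r=\frac34+\xi$, so that $|\mu|\le\frac12$, $|\xi|\le\frac14$ and $x=\frac38-\frac\xi2$. Then $I=I_0+I_1\xi+I_2\xi^2$ and $N=x(N_0-\mu N_1)$, with
\begin{align*}
I_0&=\tfrac{23}{5120}-\tfrac{83}{1280}\mu+\mu^2\big(\tfrac{329}{64}+\tfrac{57}{16}\mu-\tfrac54\mu^2\big),
&N_0&=\tfrac{99}{512}-\tfrac{203}{128}\xi-\tfrac{41}{16}\xi^2,\\
I_1&=\tfrac1{10}+\tfrac{29}{64}\mu+\mu^2\big(\tfrac{41}8-\tfrac54\mu\big),
&N_1&=\tfrac{231}{128}-\tfrac72\xi-\tfrac{15}8\xi^2,\\
I_2&=(1+2\mu)\big(\tfrac{67}{32}-\tfrac58\xi\big)+\tfrac{21}{64}.
\end{align*}

\emph{Suppose $\xi\le0$.} Use $\xi\ge-\frac14$ on the $\mu^2$ term of $I_1\xi$, and use $I_2\ge\frac{155}{64}+\frac{67}{16}\mu$. This gives
\[
I\ge\big(\tfrac{23}{5120}+\tfrac1{10}\xi+\tfrac{155}{64}\xi^2\big)+\mu\big(-\tfrac{83}{1280}+\tfrac{29}{64}\xi+\tfrac{67}{16}\xi^2\big)+Q\mu^2
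\ \ge\ 0.0034-0.085|\mu|+Q\mu^2,
\]
where $Q=\frac{247}{64}+\frac{31}8\mu-\frac54\mu^2\ge1.6$. So $I>0$. In this range $N_0\ge N_1/10$ and $0\le xN_1\le1.29$. Hence $N\ge0$ for $\mu\le0.1$. For $\mu\ge0.1$ we have $Q\ge3.85$ and $N\ge-1.29(\mu-0.1)$, so
\[
I+N\ge0.1324-1.375\mu+3.85\mu^2>0 .
\]

\emph{Suppose $\xi\ge0$.} We have $I_0\ge0.0044-0.065|\mu|+3\mu^2>0$, $I_1\ge0.1-0.46|\mu|+4.5\mu^2>0$, and $I_2\ge2.26+3.875\mu>0$. So $I>0$. In this range $xN_0\ge0.0725-0.7\xi$ and $0\le xN_1\le0.68$. Therefore
\[
I+N\ \ge\ 0.0769-0.6\,\xi+2.26\,\xi^2+
\begin{cases}-0.745\mu+5.14\mu^2&\mu\ge0,\\ -0.36|\mu|+3\mu^2&\mu\le0.\end{cases}
\]
The terms in $\xi$ are at least $-0.04$, and the terms in $\mu$ are at least $-0.028$. So $I+N>0$.

\subsection{$-\!-\!-$ Triangles}

There is no covariance term. Since $F_i\ge4\lambda_i$, the surplus of edge $i$ is
\[
F_i(\lambda_j+\lambda_l-\lambda_j\lambda_l)-3\lambda_j\lambda_l\ \ge\ 2\lambda_i(\lambda_j+\lambda_l)-3\lambda_j\lambda_l .
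\]
Summing over $i$ gives $\Theta\ge\lambda_1\lambda_2+\lambda_1\lambda_3+\lambda_2\lambda_3\ge0$.

\subsection{$+\!-\!-$ Triangles}

Let $x,p,K,B$ belong to the $+$edge, and let edges $1$ and $2$ be negative. Again there is no covariance term, and
\[
\Theta=\sum_{(i,j)\in\{(1,2),(2,1)\}}\Big[F_i\big(p+(1-p)\lambda_j\big)-\lambda_i(3p+B)+K\lambda_i\lambda_j\Big].
\]
We have $F_i\ge\lambda_i(6-2y_i)$ and $y_i\le x+y_j$. So each bracket is at least
\[
\lambda_i\Big[\big(p(3-2x)-B\big)+\big(K\lambda_j-2p\,y_j\big)\Big].
\]
The second term is nonnegative, since $K\ge2p$ and $\lambda_j\ge y_j$. The first equals $4x^2$ if $x\le\frac14$, and $(1-\frac32p)^2$ otherwise.

\subsection{$+\!+\!-$ Triangles}

Let edges $1$ and $2$ be positive, with $y_1\le y_2$, and write $p=p_1$ and $r=p_2$. Put
\[
q=p-\min\{\rho_1,\rho_2\}(y_1-t),\qquad H=2\sqrt{K_1K_2},\qquad R=3(p+r)-B_1(1-r)-B_2(1-p).
\]
Since $g\ge0$, we have $B_i\le3p_i$, and so $R\ge0$. The $-$edge has value at least $t$, and both $F^-$ and $\lambda$ are nondecreasing. Hence $\Theta$ is at least
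\[
\Psi(t)=F^-(t)(p+r-q)+\lambda(t)R-3q-B_1r-B_2p-H(q-pr).
\]
We show that $\Psi\ge0$ on the whole interval $\max\{0,y_1+y_2-1\}\le t\le y_1$. The functions $F^-$ and $\lambda$ are concave, and $p+r-q$ is nonnegative, affine and nonincreasing in $t$. So $\Psi$ is concave, and it suffices to check the two endpoints.

\paragraph{Case 1: $p=0$, or $t=0$ and $y_1+y_2\le1$.}
Here $q=0$, so $\Psi\ge g_1r+g_2p-(\sqrt{K_1}-\sqrt{K_2})^2pr$. This is nonnegative if $p=0$. Otherwise $p\le\frac12$, $p+r\le1$ and $y_2\le\frac34$. By Claim~\ref{cl:sqrt}, the subtracted term is at most $k'(p)r/40$. By~\eqref{eq:center}, $k'(p)/40\le g(p)$ for $p\le\frac12$.

\paragraph{Case 2: $1/4\le y_1\le y_2\le3/4$ and $t=y_1+y_2-1\ge0$.}
Write $p=m-\delta$ and $r=m+\delta$, where $m=\frac12+t$ and $0\le\delta\le\frac12-t$. Then $q=2t$ and $q-pr=-\big((1-m)^2-\delta^2\big)$. Also
\[
H\ge2k(m)-\tfrac54\delta^2-k'(m)^2\delta^2\ge2k(m)-4\delta^2 .
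\]
Expanding $b$ around $m$ gives $\Psi\ge\Psi_0+\delta^2\Psi_1$, where
\begin{align*}
\Psi_0&=F^-(t)+\lambda(t)\big(6m-2(1-m)b(m)\big)-6t-2m\,b(m)+2k(m)(1-m)^2\\
&=0.046875+1.06875t-5.53125t^2+19.8875t^3-11.425t^4+1.75t^5,\\
\Psi_1&=2b'(m)(1-\lambda(t))+\tfrac52m-2k(m)-1\ \ge\ 2.8125-18.1t+10.75t^2\ \ge\ -19t^2 .
\end{align*}
The last line uses $\lambda(t)\le1.9t$. Since $t\le\frac12$,
\[
\Psi\ge\Psi_0-19t^2(\tfrac12-t)^2\ge0.046+t\,(1.06-10.3t+23.6t^2)\ge0.046-0.064\,t>0 .
\]

\paragraph{Case 3: $1/4\le y_1\le y_2\le3/4$ and $t=y_1$.}
Here $q=p$ and $q-pr\ge0$, so we may replace $H$ by its upper bound $k(p)+k(r)$. The derivative of the resulting expression with respect to $r$ is
\[
F^-(t)+\lambda(t)\big(3+b(p)-b'(r)(1-p)\big)+g(p)+p\big(k(r)-(3-r)k'(r)\big).
\]
We have $F^-\ge\frac92\lambda$, $b(p)\ge\frac{13}4p-1$, $b'=2k'\le\frac92$, and $\lambda(t)\ge\frac43t=\frac{1+2p}3$. So the derivative is at least $\frac{1+2p}3(2+\frac{31}4p)-\frac{23}4p>0$.

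We may therefore take $r=p=\frac12+\mu$, with $|\mu|\le\frac12$. Then $F^-(t)\ge(5-\mu)\lambda(t)$ and $\lambda(t)\ge0.775+0.6\mu-0.3\mu^2$. Substituting these bounds,
\begin{align*}
\Psi&\ge0.1140625+0.871875\mu+\mu^2\,(8.3375+5.125\mu-4.775\mu^2+0.75\mu^3)\\
&\ge0.11-0.88|\mu|+4.4\mu^2>0 .
\end{align*}

\paragraph{Case 4: $1/4<y_1<3/4<y_2$.}
Here $r=1$ and $q=p$, so $\Psi=F^-(t)+\lambda(t)R-3p-B_1-B_2p$. This is nondecreasing in $t$, so take $t=y_1-x_2$. If $t\ge\frac57$, then $\Psi=\frac{32}7+3-B_1-B_2>0$.

Otherwise, increase $x_2$ to $\frac14$ while keeping $t=y_1-x_2$. The derivative of $\Psi$ along the way is at most $4-(F^-)'(t)-\lambda'(t)R$. For $t\le\frac12$ we have $(F^-)'\ge4.45$. For $\frac12\le t<\frac57$ we have $(F^-)'\ge2.1$, $\lambda'\ge0.9$ and $R\ge6p\ge3$. So $\Psi$ only decreases, and we arrive at Case 2.

\paragraph{Case 5: $y_1\ge3/4$.}
Here $t\ge1-x_1-x_2\ge\frac12$, and
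\[
\Psi=F^-(t)+6\lambda(t)+F_1+F_2-9\ \ge\ F^-(t)+6\lambda(t)+2(1-t)-9 .
\]
The right side is concave in $t$. It equals $0.525$ at $t=\frac12$ and $\frac{11}7$ at $t=1$.

\medskip\noindent This completes the proof of Lemma~\ref{lem:tri}.\qed

\section{1.33-Gap for Sherali--Adams}\label{sec:gap}

For a clustering, let $C(u)$ denote the cluster containing $u$.

\begin{definition}
An \emph{$R$-local solution} assigns to each $W\subseteq V$ with $|W|\le R$ a distribution $\mathcal D_W$ over clusterings of $V$. For $W'\subseteq W$, the joint law of $(C(u))_{u\in W'}$ must be the same under $\mathcal D_W$ and $\mathcal D_{W'}$. The value of the solution is $\obj(x)$, where $x_{uv}=\Pr_{\mathcal D_{\{u,v\}}}[C(u)\ne C(v)]$.
\end{definition}

Such a solution is feasible for $\Omega(R)$ rounds of Sherali--Adams on the cluster LP. Indeed, give the monomial $z_{S_1}\cdots z_{S_j}$ the probability that $S_1,\dots,S_j$ are all clusters under $\mathcal D_W$, where $W$ is any set of at most $R/2$ vertices that meets every $S_i$. Two choices of $W$ give the same number, as both agree with their union. Each lifted constraint can then be evaluated in a single $\mathcal D_W$, where it holds because $\mathcal D_W$ is supported on actual clusterings.

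\begin{theorem}[Charikar, Makarychev and Makarychev~\cite{CMM}]\label{thm:cmm}
For every $\eps>0$ there is $\gamma_0>0$ such that, for infinitely many $n_0$, some $n_0$-vertex graph $H_0$ has the following properties. Every cut contains at most a $\frac12+\eps$ fraction of the edges. There are consistent distributions over $\pm1$ assignments to all sets of at most $n_0^{\gamma_0}$ vertices, under which the edges are cut with average probability at least $1-\eps$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
\emph{The instance.} Replace each vertex $a$ of $H_0$ by $\deg(a)$ nodes, giving $N$ nodes in total. A random bijection, for each $a$, between its edges and its nodes turns $E(H_0)$ into a perfect matching. Take the union of $D$ independent matchings of this kind.

A fixed cut of the nodes induces a random cut of $H_0$, by picking a random node for each vertex. So it contains at most a $\frac12+\eps$ fraction of the new edges in expectation. A transposition in one bijection changes its size by at most $2$. By Azuma's inequality, the fraction exceeds $\frac12+2\eps$ with probability $e^{-\Omega(\eps^2DN)}$. For a large enough $D=O(\eps^{-2})$, a union bound over the $2^N$ cuts gives a $D$-regular multigraph whose maximum cut fraction is at most $\frac12+2\eps$.

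Now replace each node by $L=\lceil\eps^{-2}\rceil$ copies and each edge by $K_{L,L}$. This preserves the maximum cut fraction. The resulting multigraph $H$ is regular of degree $\Delta=DL$, its edge multiplicities are at most $D\le\eps^2\Delta$, and it has equally many copies of each edge of $H_0$.

The vertices of our instance are the $n=O_\eps(n_0^2)$ edges of $H$. Two of them form a $+$edge if they share a node. The number of $+$edges is $(1-O(\eps))\Delta n$.

\medskip\emph{The local solution.} The nodes of $H$ inherit signs from $H_0$. By flipping all signs with probability $\frac12$, we may assume that each sign is uniform. Given the signs, put each cut edge in the cluster of its positive endpoint, and make each uncut edge a singleton. The cluster of an edge depends on $O(\Delta)$ signs. To define $\mathcal D_W$, sample the signs relevant to $W$ using Theorem~\ref{thm:cmm}, and fix the others arbitrarily. This is an $R$-local solution with $R=\Omega(n_0^{\gamma_0}/\Delta)=n^{\Omega_\eps(1)}$.

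No $-$edge is ever violated. Two edges at a node $a$ are together unless $a$ is negative or one of them is uncut. There are $2n/\Delta$ nodes, so the value is at most
\[
\frac{2n}\Delta\binom\Delta2\cdot\frac12+2\Delta\cdot\eps n\ \le\ \Big(\frac12+2\eps\Big)\Delta n .
\]

\emph{Integral solutions.} Fix an optimal clustering. Each cluster $C$ has size at most $4\Delta$, since otherwise isolating any of its members would lower the cost. Let $n_a$ be the number of edges of $C$ at node $a$, and call $a$ \emph{heavy} if $n_a\ge\eps\Delta$. There are at most $8/\eps$ heavy nodes. Assign each edge of $C$ to one of its endpoints, choosing a heavy one if possible. A heavy node receives at least $n_a-8D/\eps\ge n_a-8\eps\Delta$ edges. So if node $a$ receives $n_a'$ edges, then
\[
\sum_an_a^2\le\sum_a(n_a')^2+O(\eps)\Delta|C| .
\]
Let $\Delta h_a$ be the number of edges assigned to $a$ over all clusters, so that $h_a\in[0,1]$. The number of $+$edges inside clusters is then at most $\frac12\Delta^2\sum_ah_a^2+O(\eps)\Delta n$.

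Let $ab$ be a uniformly random edge of $H$. For a set $A$ containing a $\mu$ fraction of the nodes, put $f=1_A-\mu$. Rounding $f$ independently to signs shows that $\E[f(a)f(b)]\ge-4\eps$. By regularity, $ab$ therefore meets $A$ with probability at most $2\mu-\mu^2+4\eps$.

The quantity $\frac\Delta n\sum_ah_a^2$ equals $\E[h_a^2+h_b^2]$. It also equals the mean of $h$ at the assigned endpoint, which is at most $\E[\max\{h_a,h_b\}]$. Let $\mu_s$ be the fraction of nodes with $h_a\ge s$. Then
\begin{align*}
\frac\Delta n\sum_ah_a^2&\le\E\big[2\max\{h_a,h_b\}-h_a^2-h_b^2\big]\\
&\le\int_0^1\big(4\mu_s-2\mu_s^2+8\eps-4s\mu_s\big)\,ds\ \le\ \int_0^12(1-s)^2\,ds+8\eps\ =\ \frac23+8\eps .
\end{align*}
So at most $(\frac13+O(\eps))\Delta n$ of the $+$edges lie inside clusters, and the optimum is at least $(\frac23-O(\eps))\Delta n$. The gap is at least $\frac43-O(\eps)$, and rescaling $\eps$ proves the theorem.
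\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:budget}}\label{app}

\paragraph{$+$edges.} The inequality is equivalent to
\begin{equation}\label{eq:plus}
F^+\le\frac{6x}{1+x}\Big(1+2^x(1.35x-0.65)\Big).
\end{equation}
For $x\le\frac14$, it suffices to show $2^x(0.65-1.35x)\le\frac23-x-\frac23x^2$. By convexity, $2^x\le1+0.76x$ in this range. So the right side exceeds the left by at least $\frac1{60}-0.144x+0.359x^2>0$.

For $x=\frac12+v$ with $|v|\le\frac14$, we have $F^+=\frac{33}{16}+\frac{13}2v+5v^2$. Let $\Lambda$ be $(1+x)$ times the right side minus the left side of~\eqref{eq:plus}. Replace $2^v$ by its Taylor polynomial of degree two. The remainder has the sign of $v$ and is multiplied by $6\sqrt2\,x\,(0.025+1.35v)$. So the replacement can increase $\Lambda$ only for $-\frac1{54}<v<0$, and then by less than $10^{-7}$. The resulting polynomial, with coefficients shown to five decimals, is
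\[
0.01232+0.20072v+1.59769v^2+4.36696v^3+2.75183v^4 .
\]
Thus $\Lambda>0$ for $v\ge0$. For $v=-\eta<0$, the bound $\eta^4\ge0.4\eta^3-0.04\eta^2$ gives
\begin{align*}
\Lambda&\ge0.0123-0.201\eta+1.48\eta^2-3.27\eta^3\\
&=3.27(\tfrac14-\eta)(\eta-0.1)^2+0.004125-0.0048\eta+0.0085\eta^2>0 .
\end{align*}
For $x\ge\frac34$, the left side of~\eqref{eq:plus} is constant and the right side is increasing.

\paragraph{$-$edges.} For $y\le\frac57$, it suffices to show
\[
3+2^{-y}(20.4-16.2y)-(2-y)(11.4-8y+1.4y^2)\ge0 .
\]
By Taylor's theorem, $2^{-y}\ge1-0.6932y+0.24y^2-0.056y^3$. So the left side is at least
\[
0.6-2.95y+5.29y^2-3.6y^3+0.9y^4=0.9(y^2-2y+0.7)^2+0.159-0.43y(1-y)>0 .
\]
For $y\ge\frac57$, that is $x\le\frac27$, we need $1.35y+(2^{1+x}-1)(1.35y-\kappa)\ge\frac{32}{21}$. The function $1.35y-\kappa$ is concave, and checking the two endpoints shows that it is at least $0.35+0.2x$. Also $2^{1+x}-1\ge1+1.38x$. So the left side is at least $1.7-0.667x+0.276x^2\ge1.53>\frac{32}{21}$.\qed

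\end{document}
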